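\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defin}[thm]{Definition}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\Cay}{\operatorname{Cay}}
\newcommand{\rev}{\mathrm{rev}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title[Hamilton decompositions of Cayley graphs]{Hamilton Decompositions of Abelian Cayley Graphs of at Least Polylogarithmic Valency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there is a constant $C$ such that every connected Cayley graph of an abelian group of order $n$, whose valency is even and at least $\log^C n$, can be decomposed into Hamilton cycles. This proves a conjecture of Alspach from 1984 for these valencies. No expansion is assumed. The result extends to all finite groups, provided that the connection set is a union of conjugacy classes.
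\end{abstract}
\maketitle

\section{Introduction}

A \emph{Hamilton decomposition} of a graph is a partition of its edges into Hamilton cycles. It is an old problem to decide how much symmetry is needed to force such a decomposition. Let $\Gamma$ be a finite group and let $S=S^{-1}\subseteq\Gamma\setminus\{1\}$. The \emph{Cayley graph} $\Cay(\Gamma,S)$ has vertex set $\Gamma$, and $x$ is joined to $xs$ for every $s\in S$. Its valency is $|S|$.

\begin{conj}[Alspach \cite{Alspach}]\label{conj}
Every connected Cayley graph of even valency on a finite abelian group has a Hamilton decomposition.
\end{conj}

We prove this whenever the valency is at least polylogarithmic in the order of the group. Commutativity is needed only in a weak form.

\begin{thm}\label{main}
There is a constant $C$ with the following property. Let $\Gamma$ be a group of order $n\ge3$ and let $S=S^{-1}\subseteq\Gamma\setminus\{1\}$ be a generating set which is a union of conjugacy classes. If $|S|$ is even and $|S|\ge\log^C n$, then $\Cay(\Gamma,S)$ has a Hamilton decomposition.
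\end{thm}

The conjugacy condition is automatic if $\Gamma$ is abelian. In general it cannot be omitted, even for $|S|=n/10$. This follows from a construction of Bryant and Dean~\cite{BD}, which we recall in Section~\ref{completing}. We do not prove Conjecture~\ref{conj} for valencies below $\log^C n$.

Earlier work on Conjecture~\ref{conj} falls into two groups. The first uses explicit constructions. Bermond, Favaron and Mah\'eo~\cite{BFM} settled valency $4$, and Westlund, Liu and Kreher~\cite{WLK} settled valency $6$ for groups of odd order. Liu~\cite{Liu1,Liu2} dealt with minimal generating sets (under a stronger minimality condition if $n$ is even). Alspach, Bryant and Dyer~\cite{ABD} dealt with Paley graphs.

The second group relies on expansion. K\"uhn and Osthus~\cite{KO1,KO2} proved that large robust expanders which are regular of even linear degree have Hamilton decompositions. For sparse spectral expanders, approximate decompositions were found by Dragani\'c, Kim, Lee, Munh\'a Correia, Pavez-Sign\'e and Sudakov~\cite{DKL}, who applied this to random Cayley graphs. Brada\v{c} and Janzer~\cite{BJ} and M\"uyesser~\cite{Mu} found a single Hamilton cycle in regular graphs of polylogarithmic degree with a small two-sided spectral gap.

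The graphs in Theorem~\ref{main} need not expand at all. If the valency is $d$, they may have diameter of order $n/d$, and a balanced cut with only $2d-2$ edges. They were shown to be Hamiltonian by Wang and Xu~\cite{WX}. Bedert, Dragani\'c, M\"uyesser and Pavez-Sign\'e~\cite{BDMP} proved that all large connected Cayley graphs of valency at least $n^{1-c}$ are Hamiltonian, and raised the question of decompositions under such a density assumption.

Parts of our proof resemble the method of iterative improvements, which Knox, K\"uhn and Osthus~\cite{KKO} introduced in order to pack Hamilton cycles in random graphs. The main new ingredient is a way of splitting a Cayley graph \emph{exactly} into acyclic regular pieces. It uses $4$-cycles in place of expansion.

\section{Sketch of proof and organisation of the paper}

Let $d=2k$ be the valency. We think of the $k$ Hamilton cycles as colours. In~\cite{KKO} a regular graph is split into $2$-factors, whose cycles are then merged using a random reservoir of edges. The reservoir is damaged by this. So its leftover is handed on to a fresh random graph, and this is repeated until a degree count shows that nothing more needs to be covered. We keep the scheme of merging the cycles of $2$-factors, and proceed as follows.
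\begin{itemize}
\item[(1)] Cover the vertices by translates of one expanding subgraph. We call these \emph{tiles}.
\item[(2)] Divide the colours into \emph{batches}. Each batch selects a sparse random subset of every tile. For each colour of the batch, cover this subset by a system of paths called a \emph{router}. By exchanging edges between routers, we will be able to merge all cycles of a colour which meet the subset. Join the routers of each colour by a few edges.
\item[(3)] For each batch, put the other vertices into random layers. Distribute all remaining edges among the batches, so that each batch has exactly the right degrees and its edges run forwards through the layers.
\item[(4)] By K\H{o}nig's theorem each batch splits into $2$-factors. Every cycle of these meets a router, so they can be turned into Hamilton cycles.
\end{itemize}
There are three obstacles.
\begin{itemize}
\item[(a)] The edges left over from Step 2 are far from random, and are correlated with the choices on which Step 3 depends.
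\item[(b)] A random distribution in Step 3 gets the degrees only approximately right, and without expansion small errors can add up across a sparse cut.
\item[(c)] Some cuts may be so small that each colour has to get precisely its share of them.
\end{itemize}

Two of our steps resemble the handing on of leftovers in~\cite{KKO}. For (a), the first half of the batches takes its routers from a reservoir whose leftover is handed to the second half, whose random choices are independent of it, and vice versa. For (b), we remove the errors of a batch by handing them on to other batches through a fresh reservoir. After five such rounds all errors sit in one batch, where they vanish because the graph is regular. These rounds are possible since every edge $xy$ has $d$ parallel copies $(tx)(ty)$ next to it, over which errors can be averaged. For (c), we show that the very small cuts come from a normal subgroup, and we colour the edges between its cosets in advance.

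Several tools are adapted from earlier work. Random layers were used to exclude short cycles by Alon~\cite{Alon}. Routers for a single Hamilton cycle are due to Bowtell, Montgomery, M\"uyesser and Pokrovskiy (see~\cite{Mu}), and switches made from even cycles appear in~\cite{HMMP,Mu}. Exchanging edges between two colours is the basic move in~\cite{BFM,Liu1}. Lemma~\ref{exp}(iii) is a variant of a sampling lemma of Ferber, Han, Mao and Vershynin (see~\cite{Mu}), and connecting lemmas similar to Lemma~\ref{connect} can be found in~\cite{BJ,Mu}.

Section~\ref{notation} fixes notation. Section~\ref{expanders} collects facts about expanders, which are used in Section~\ref{merging} to build routers. In Section~\ref{cuts} we deal with (c) and choose the tiles. Steps 2 and 3 are carried out in Sections~\ref{planting} and~\ref{splitting}, and Step 4 in Section~\ref{completing}.

\section{Notation and tools}\label{notation}

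Throughout, $G=\Cay(\Gamma,S)$ is as in Theorem~\ref{main} and $d=|S|=2k$. Logarithms are natural. The neighbourhood of $x$ is $xS=Sx$, and both left and right multiplications are automorphisms of $G$. Put
\begin{gather*}
T=\lceil\log^{10}n\rceil,\quad z=T^{-102},\quad \omega=T^{-117},\quad L=7/\omega,\quad M=T^{400},\quad q=2T^{20000},\\
\sigma=q^{-1/2},\quad \mu=100\log n,\quad \delta_4=q^{-12},\quad \delta_{j-1}=\delta_j^{20}\quad(1\le j\le4).
\end{gather*}
We take $C$ so large that $d\ge\delta_0^{-100}$. Since $n>\log^C n$, we may also assume that $n$ is large. Divide the colours $1,\dots,k$ into $q$ \emph{batches} of sizes $k_1,\dots,k_q\in\{\lfloor k/q\rfloor,\lceil k/q\rceil\}$.

An \emph{arc} $(x,y)$ is an oriented edge, and its \emph{direction} is $x^{-1}y$. Each vertex $v$ has two \emph{slots} $v^+$ and $v^-$. For a real function $\xi$ on arcs, let
$$\partial\xi(v^+)=\sum_y\xi(v,y),\qquad \partial\xi(v^-)=\sum_x\xi(x,v).$$
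We view sets and signed lists of arcs as such functions. If $m$ is a function on slots, then $m^{\rev}$ is obtained by interchanging $v^+$ and $v^-$ for all $v$.

An event holds \emph{with very high probability} (wvhp) if it fails with probability $O(n^{-K})$ for every fixed $K$. Thus polynomially many such events hold simultaneously wvhp. Concentration statements made without further comment follow from the Chernoff--Hoeffding bounds or the bounded differences inequality. Besides the classical theorems on matchings, edge colourings and integral flows, we use the following.
\begin{itemize}
\item[(F1)] (Local lemma, see~\cite{MR}.) Consider independent random choices, and bad events each determined by two of them. If for each choice the bad events involving it have total probability at most $1/8$, then all bad events can be avoided.
\item[(F2)] (See~\cite{KS}.) A $\lambda$-edge-connected multigraph on $N$ vertices has at most $N^{2j}$ cuts of size at most $j\lambda$, for every integer $j\ge1$.
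\item[(F3)] (Matrix Bernstein inequality~\cite{Tropp}.) Let $Y_j$ be independent symmetric $N\times N$ matrices with $\mathbb EY_j=0$, $\|Y_j\|\le R$ and $\|\sum\mathbb EY_j^2\|\le v$. Then $\mathbb P[\|\sum Y_j\|\ge t]\le2N\exp(-t^2/(2v+2Rt/3))$.
\item[(F4)] (Nash-Williams and Tutte, see~\cite{Diestel}.) A multigraph has $k$ edge-disjoint spanning trees if every partition of its vertices into $p$ parts has at least $k(p-1)$ edges between different parts.
\end{itemize}

\section{Expanders}\label{expanders}

For a vertex set $U$ of a graph, let $\vol(U)$ be the sum of its degrees and let $\cut(U)$ be the number of edges leaving it. A graph without isolated vertices is a \emph{$\gamma$-expander} if $\cut(U)\ge\gamma\min\{\vol(U),\vol(U^c)\}$ for all $U$. All graphs in this and the next section have at most $2n$ vertices.

\begin{lemma}\label{exp}
Let $J$ be a bipartite $\gamma$-expander with classes $X,Y$, where $\log^{-3}n\le\gamma\le1$.
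\begin{itemize}
\item[\rm(i)] An induced subgraph in which every vertex keeps a $(1-\gamma/4)$-fraction of its degree is a $\gamma/2$-expander.
\item[\rm(ii)] If $|X|=|Y|$ and all degrees are $(1\pm\gamma/10)D$, then $J$ has a perfect matching.
\item[\rm(iii)] Suppose that all vertices of $X$ have degree at least $T^2/p$. Keep the vertices of $Y$ independently, with probabilities in $[p,5p]$. Then wvhp the resulting graph is a $\gamma/40$-expander. The same holds if we keep a uniformly random set of $p|Y|$ vertices of $Y$.
\item[\rm(iv)] Suppose that all degrees are at least $T^2/p$. Keep the edges independently, with probabilities in $[p,5p]$. Then wvhp the resulting graph is a $\gamma/40$-expander.
\end{itemize}
\end{lemma}

\begin{proof}
Primes refer to the subgraph.

(i) If $U$ is the side of smaller volume of a cut of the subgraph, then $\cut'(U)\ge\gamma\vol'(U)-\gamma\vol(U)/4\ge\gamma\vol'(U)/2$.

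(ii) Suppose that $U\subseteq X$ and $|N(U)|<|U|$. Let $U'=Y\setminus N(U)$, so $|X\setminus U|<|U'|$. Then
$$\cut(U\cup N(U))=\vol(N(U))-\vol(U)=\vol(X\setminus U)-\vol(U')\le\gamma D\min\{|U|,|U'|\}/5,$$
contrary to expansion. So Hall's condition holds.

(iii) For $y\in Y$ let $Q_y=\operatorname{diag}(\one_{N(y)})-\one_{N(y)}\one_{N(y)}^{\mathsf T}/\deg(y)$, and let $\Lambda$ be the diagonal matrix of degrees on $X$. The matrices $\Lambda^{-1/2}Q_y\Lambda^{-1/2}$ are positive semidefinite, have norm at most $p/T^2$, and their sum has norm at most $1$. By (F3), wvhp their sum over the kept vertices is within $p\gamma/10$ of its mean in norm. Also wvhp $\deg'(x)\le6p\deg(x)$ for all $x\in X$.

Let $W$ be a side of a cut of the subgraph, chosen so that $U=W\cap X$ has $\vol(U)\le\vol(X\setminus U)$. Put $a_y=\min\{e(y,U),e(y,X\setminus U)\}$. Then $\one_U^{\mathsf T}Q_y\one_U=e(y,U)e(y,X\setminus U)/\deg(y)$ lies in $[a_y/2,a_y]$. Placing every $y\in Y$ with the majority of its neighbours shows that $\sum_{y\in Y}a_y\ge\gamma\vol(U)$. Hence
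$$\cut'(W)\ge\sum_{y\text{ kept}}\one_U^{\mathsf T}Q_y\one_U\ge\Big(\frac12-\frac1{10}\Big)p\gamma\vol(U)\ge\frac\gamma{15}\vol'(U).$$
Since $\vol'(W)\le2\vol'(U)+\cut'(W)$, the first assertion follows. For the second, condition on keeping exactly $p|Y|$ vertices, which has probability at least $1/(2n+1)$.

(iv) $J$ is $\gamma T^2/p$-edge-connected. By (F2) and a union bound, wvhp every cut keeps at least a $p/2$-fraction of its edges. Also wvhp every vertex keeps at most a $6p$-fraction of its edges.
\end{proof}

\begin{lemma}\label{connect}
Consider a bipartite graph with a vertex set $W$ whose deletion leaves a $(\log^{-3}n)$-expander $J$ with all degrees in $[D,2D]$, where $D\ge T^3$. Suppose that each vertex of $W$ has at least $D$ neighbours in $J$, and each vertex of $J$ has at most $D/T^3$ neighbours in $W$. Suppose we are given pairs of distinct vertices of $W$, with each vertex in at most two pairs, and for each pair a length in $[T,2T]$ of the correct parity. Then the pairs can be joined by paths of these lengths whose interiors are disjoint and lie in $J$.
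\end{lemma}

\begin{proof}
Let $P$ be the transition matrix of the simple random walk on $J$. By Cheeger's inequality its second eigenvalue is at most $1-\frac12\log^{-6}n$. So for $j\ge T/4$ we have $P^j(u,v)=\Theta(1/|J|)$ whenever parity permits.

Fix a pair $a,b$ with prescribed length $m+2$. Let $\alpha_j$ be the law of the walk after $j$ steps, started at a uniformly random neighbour of $a$ in $J$, and define $\beta_j$ in the same way for $b$. All values of $\alpha_j$, $\beta_j$ and $P^{j+1}$ are at most $1/D$. Let $x_0\dots x_m$ be the first of these walks, conditioned on $x_m\in N(b)$. By reversibility, for $i\le j$,
$$\mathbb P[x_i=u,\ x_j=v]=O\big(|J|\,\alpha_i(u)P^{j-i}(u,v)\beta_{m-j}(v)\big).$$
One of $i$, $j-i$, $m-j$ is at least $T/4$. It follows that $\mathbb P[x_i=x_j]=O(1/D)$ for $i<j$, and that $\mathbb P[x_i=u]=O(\alpha_i(u)+\beta_{m-i}(u))$. So the walk is a path with probability at least $1/2$, and we condition on this too.

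Choose these paths independently for all pairs. The sum of $\alpha_0(u)+\beta_0(u)$ over all pairs is at most $2T^{-3}\deg(u)/D$, and this bound is preserved by $P$. So the expected number of paths through any vertex is $O(T^{-2})$. Thus each path meets $O(1/T)$ others in expectation, and (F1) applies.
\end{proof}

\section{Merging cycles}\label{merging}

\begin{defin}\label{routerdef}
Let $I$ be a set of colours, and for $i\in I$ let $A_i,B_i$ be disjoint subsets of a set $V$. A \emph{router} on $V$ consists of edge-disjoint graphs $R_i$ $(i\in I)$ on $V$ with the following properties.
\begin{itemize}
\item[\rm(a)] In $R_i$, the vertices of $A_i\cup B_i$ have degree $1$ and all others have degree $2$.
\item[\rm(b)] Let $F_i\supseteq R_i$ be any edge-disjoint $2$-regular graphs. Then the edges of $\bigcup R_i$ can be recoloured so that, for every $i\in I$, the cycles of $F_i$ which meet $V$ are replaced by one cycle on the union of their vertex sets.
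\end{itemize}
\end{defin}

\begin{lemma}\label{router}
Let $F$ be a bipartite graph with classes $X,Y$, and let $W\subseteq V(F)$ be such that $J=F-W$ is a $(\log^{-2}n)$-expander. Suppose that every vertex of $F$ has $(1\pm1/T)D$ neighbours in $J$ and at most $D/T^{10}$ neighbours in $W$, where $D\ge T^{100}$. Let $|I|\in\{2,3\}$. For $i\in I$ let $A_i,B_i\subseteq W$ be disjoint, with $|B_i|\ge|J|/T^{20}$ and
\begin{equation}\label{balance}
|X\setminus A_i|=|Y\setminus B_i|,\qquad |Y\setminus A_i|=|X\setminus B_i|.
\end{equation}
Then $F$ contains a router on $V(F)$.
\end{lemma}

\begin{proof}
By double counting, $|W|\le2|J|/T^{10}$ and both classes of $J$ have size $(1\pm O(1/T))|J|/2$. By (\ref{balance}), $|A_i|=|B_i|$. Split the edges of $F$ uniformly at random into graphs $F^0$ and $F^i$ $(i\in I)$. Wvhp every vertex has $(1\pm2/T)D'$ neighbours in $J$ in each of them, where $D'=D/(|I|+1)$, and Lemma~\ref{exp}(iv) applies to each $F^i-W$. Every graph below arises from a bounded number of applications of Lemma~\ref{exp}, so `expander' will mean $\Omega(\log^{-2}n)$-expander.

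\medskip\noindent\textbf{Switches.} Take a random subset of $V(J)$ of density $T^{-6}$. Wvhp it contains at most $2D/T^6$ neighbours of each vertex, and it spans a nearly regular subgraph of $F^0$ of large degree on at least $|J|/(2T^6)$ vertices. A graph of average degree at least $4$ has a cycle of length at most $4\log n$. So in this subgraph we can greedily choose $|B_i|-1$ cycles for each $i\in I$, all vertex-disjoint. Call them the \emph{switches} of $i$. Let $W'$ consist of $W$ and the vertices of all switches. Give each $i$ a \emph{partner} $i'\in I\setminus\{i\}$.

Let $v_0v_1\dots v_{2\ell-1}$ be a switch of $i$, with indices modulo $2\ell$. Let $M_0\ni v_0v_1$ and $M_1$ be its perfect matchings. Consider the sets of pairs $K=\{v_jv_{-j}:1\le j<\ell\}$ and $K^-=K\setminus\{v_1v_{-1}\}$. Both $M_0\cup K$ and $M_1\cup K$ are paths from $v_0$ to $v_\ell$ through all the $v_j$. Consequently $M_0\cup K^-$ consists of a $v_0v_1$-path and a $v_{-1}v_\ell$-path, while $M_1\cup K^-$ consists of a $v_0v_{-1}$-path and a $v_1v_\ell$-path.

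We will put a subdivision of $M_0\cup K^-$ into $R_i$ and a subdivision of $M_1\cup K$ into $R_{i'}$, where only the pairs in $K$ are subdivided. Exchanging $M_0$ and $M_1$ then does not change the vertex set of any cycle of colour $i'$. If the two paths of colour $i$ lie on different cycles, it merges these cycles.

\medskip\noindent\textbf{Construction of $R_i$.} Let $N=|B_i|$. Choose uniformly random $N$-sets $X_1\subseteq X\setminus W'$ and $Y_*\subseteq Y\setminus W'$, and enumerate $A_i,B_i,X_1,Y_*$. We build $2N$ disjoint paths. For $1\le j\le N$, the path $P_j$ starts at the $j$th vertex of $B_i$. It traverses the second path of the $(j-1)$st switch of $i$ and the first path of the $j$th switch of $i$, where these exist, and stops at the $j$th vertex of $X_1$. On its way, $P_1$ also traverses the path $M_1\cup K$ of every switch for which $i$ is the partner, and every vertex of $W'\setminus A_i$ which has not yet been accounted for. The path $P'_j$ joins the $j$th vertices of $Y_*$ and $A_i$.

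To realise these paths we must join certain pairs in $W'\cup X_1\cup Y_*$, with each vertex in at most two pairs. Fix a length in $\{T,T+1\}$ of the correct parity for each pair. This determines how many vertices of each class will be used. The number used in $X$ exceeds the number used in $Y$ by $|B_i\cap X|-|A_i\cap Y|$, which equals $|X|-|Y|$ by (\ref{balance}). So equally many vertices of $X$ and $Y$ remain. By adding $2$ to fewer than $N$ of the lengths, we make this number a multiple of $N$, say $(\nu-1)N$.

Let $U$ be a random subset of density $1/T$ of $V(F)\setminus(W'\cup X_1\cup Y_*)$. Wvhp $F^i[U]$ is an expander, and in $F^i$ every vertex has $(1\pm o(1))D'/T$ neighbours in $U$ and at most $3D/T^6$ in $W'\cup X_1\cup Y_*$. So Lemma~\ref{connect} provides the required connections through $U$.

Split the remaining vertices uniformly at random into $N$-sets $X_2,\dots,X_\nu\subseteq X$ and $Y_1,\dots,Y_{\nu-1}\subseteq Y$. Consider two consecutive sets in the sequence $X_1,Y_1,X_2,\dots,X_\nu,Y_*$. Wvhp all degrees between them in $F^i$ are $(1\pm O(1/T))2D'N/|J|$. Wvhp they also span an expander, by Lemma~\ref{exp}(i),(iii). (For the pair $X_1,Y_1$, first sample $X_1$, then delete the used vertices of $Y$, and then sample $Y_1$. The last pair is symmetric.) So by Lemma~\ref{exp}(ii) they are joined by a perfect matching. Let $R_i$ consist of these matchings and the paths $P_j,P'_j$. It is a union of $N$ paths from $B_i$ to $A_i$ which cover $V(F)$, the $j$th of which contains $P_j$. So (a) holds.

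To check (b), go through all switches in turn, and exchange $M_0$ and $M_1$ whenever the two paths of the switch lie on different cycles. Vertex sets of cycles only ever merge. After the $j$th switch of $i$ has been considered, the vertices of the $j$th and $(j+1)$st paths of $R_i$ lie on the same cycle of colour $i$.
\end{proof}

\section{Small cuts and tiles}\label{cuts}

Call a subgroup $K$ \emph{tight} if $|K|\ge d/2$ and $|K||S\setminus K|\le Md$. So $\Gamma$ is tight, and a tight subgroup misses at most $2M$ elements of $S$. If neither of two tight subgroups contains the other, then their intersection has at most half the size of each, and so it is tight. Hence there is a unique minimal tight subgroup $H$, and $H$ is normal. Put
$$h=|H|,\qquad S_0=S\cap H,\qquad d_0=|S_0|\ge d-2M,\qquad G_0=\Cay(\Gamma,S_0).$$
Then $S_0$ is a union of conjugacy classes. By minimality $S_0$ generates $H$, and
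\begin{equation}\label{minimal}
|K||S_0\setminus K|>Md/2\quad\text{for every proper subgroup $K$ of $H$ with $|K|\ge d/2$}.
\end{equation}
The components of $G_0$ are the cosets of $H$, which we simply call \emph{cosets}.

\begin{lemma}\label{bigcuts}
If a coset is split into two sets of size greater than $M$, then at least $Md/10$ edges join them.
\end{lemma}

\begin{proof}
We may assume that the sets are $U$ and $H\setminus U$, and we work in $G_0[H]$. Suppose that $\cut(U)<Md/10$. Let $x$ lie in $b$ cut edges. There are $b(d_0-b)$ pairs $s,t\in S_0$ with $tx\in U$ and $xs\notin U$. For each of them, one of the two edges from $txs$ to $tx$ and $xs$ is a cut edge. So $b(d_0-b)\le2\cut(U)$, and hence $b\le M$ or $b\ge d_0-M$. There are at most $M/4$ vertices of the second kind. Move them all to the opposite side. This gives a set $U'\ne\emptyset,H$ with $\cut(U')<Md/5$, such that every vertex lies in at most $2M$ cut edges.

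If $x\in U'$ and $xs\notin U'$, then $tx\in U'$ and $txs\notin U'$ for all but $4M$ elements $t\in S_0$. So $|U's\setminus U'|$ is either $0$ or at least $d/2$. These numbers sum to $\cut(U')$. Hence the proper subgroup $K=\{g\in H:U'g=U'\}$ misses at most $M$ elements of $S_0$. By symmetry, so does $K'=\{g\in H:gU'=U'\}$. For $s\notin K$, the set $U's\setminus U'$ is a nonempty union of right cosets of $K'$. So $\cut(U')\ge|K'||S_0\setminus K|$, and similarly $\cut(U')\ge|K||S_0\setminus K'|$. The product of these two bounds contradicts (\ref{minimal}).
\end{proof}

The edges of $G$ outside $G_0$ are called \emph{cross edges}. By a \emph{class} of colours we mean either the union of batches $1,\dots,4$, or any other single batch.

\begin{lemma}\label{cross}
The cross edges can be oriented and partitioned into sets $C_1,\dots,C_k$ as follows.
\begin{itemize}
\item[\rm(i)] Each $C_i$ connects all the cosets, and has at most $5M^2$ endpoints in each coset.
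\item[\rm(ii)] The cross edges at any vertex have colours in distinct classes.
\item[\rm(iii)] There are signed lists $\psi_i$ of arcs of $G_0$ with $\partial\psi_i=\partial C_i$. In each coset, $\psi_i$ has at most $M^4$ terms, and all the $\psi_i$ together have at most $d^{0.9}$ terms of any given direction.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $H\ne\Gamma$, so $d_0<h\le Md$. Let $c=d-d_0\le2M$. The cross edges fall into \emph{bundles} $\{(gx)(gy):g\in H\}$, each of which is a perfect matching between two cosets. The bundles form a $c$-regular multigraph $\overline G$ on the cosets. If $h$ is odd, then $S_0$ contains no involution, so $c$ is even.

We first pair up $H$, leaving one element if $h$ is odd. Keep each edge of $G_0[H]$ with probability $d^{-1/2}$. Wvhp all degrees are then $(1\pm d^{-1/5})d_0/\sqrt d$, and each direction occurs at most $2h/\sqrt d$ times. By Vizing's theorem, this graph has a matching which misses at most $3d^{-1/5}h$ vertices. Pair up the missed vertices, using opposite vertex classes if $G_0[H]$ is bipartite. Each such pair is joined by a walk of odd length at most $7M$, since the components of the bipartite double cover of $G_0[H]$ have diameter at most $6h/d_0$. If $h$ is odd, then the same holds for any two vertices of $H$.

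In each bundle fix a base edge $xy$. For each pair $g,g'$ form the \emph{couple} of arcs $(gx,gy)$, $(g'y,g'x)$. If $h$ is odd, choose the base edges so that the unpaired edges are vertex-disjoint. Orient these according to an Eulerian orientation of $\overline G$ and give them colour $k$. Let $k'=k-1$ if $h$ is odd, and $k'=k$ otherwise.

\medskip\noindent\textbf{Claim:} \emph{The multigraph formed by the couples has $k'$ edge-disjoint spanning trees.}\medskip

Let $U\ne\emptyset,\Gamma$ be a union of cosets which is left by $\lambda$ bundles. Let $K,K'\supseteq H$ be its stabilisers under right and left multiplication. As in the previous proof, $\lambda h\ge|K'||S\setminus K|$ and $\lambda h\ge|K||S\setminus K'|$. Also $|K|\ge d+1-|S\setminus K|$, and likewise for $K'$.

Suppose that $K$ and $K'$ both miss at least two elements of $S$. Then $\lambda\ge2$ and $\lambda h\ge2(d-1)$. So either $\lambda\ge3$, or $\lambda=2$ and $h\ge d-1$. In both cases $\lambda\lfloor h/2\rfloor\ge2k'$.

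Otherwise, say $S\setminus K=\{s\}$. Then $s$ is an involution which commutes with $K$, so $K$ has index $2$. Thus $|U|=n/2$ and $\lambda h=n/2\ge d$. Since $\lambda$ is even when $h$ is odd, we get $\lambda\lfloor h/2\rfloor\ge k'$.

A partition into at least three parts has at most one part of size $n/2$. So the claim follows from (F4).

\medskip
Each tree uses at most one couple of each bundle. In each bundle, reserve one place for colour $i$ if the $i$th tree uses it, and share the other places as equally as possible among all colours. Then each colour has at most $M+2$ places per bundle, which gives (i). We now assign couples to places, bundle by bundle. Condition (ii) excludes only $O(M^2d/q)<h/10$ places for each couple, and only that many couples for each place. So Hall's theorem gives a suitable assignment.

For an odd walk $x_0\dots x_\ell$, the list $(x_0,x_1)-(x_2,x_1)+(x_2,x_3)-\dots+(x_{\ell-1},x_\ell)$ is mapped by $\partial$ to $\one_{x_0^+}+\one_{x_\ell^-}$. Let $\psi_i$ be the sum of these lists for the walks from $gx$ to $g'x$ and from $g'y$ to $gy$, over all couples of colour $i$. These walks are right translates of the walk joining $g$ and $g'$. If $h$ is odd, add to $\psi_k$ the lists for walks which join the tails of the unpaired arcs to their heads within each coset. Right translation permutes directions, so in each coset each direction is used $O(chd^{-1/2}+chMd^{-1/5}+cM)<d^{0.9}$ times. This gives (iii).
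\end{proof}

Let $Z,\overline Z\subseteq\Gamma$. The associated \emph{tile} is the bipartite graph on disjoint copies of $Z$ and $\overline Z$, in which adjacency is inherited from $G_0$. We call $Z$ and $\overline Z$ its \emph{sides}, and a bar always denotes the opposite side. Sides are regarded as different objects even if they coincide as sets. For $v\in Z$, let $d_Z(v)d_0$ be its degree in the tile. Call $v$ \emph{good} in $Z$ if at least $0.9d_0^2$ pairs $t,t'\in S_0$ satisfy $tv\in\overline Z$ and $t'tv\in Z$.

\begin{lemma}\label{tiles}
There is a family of tiles, each of which is an $\Omega(1/\log n)$-expander with all $d_Z(v)\ge0.49$, such that every vertex lies in at most $\mu$ sides. Moreover, each vertex $v$ can be given a \emph{home} side $Z(v)$ in which it is good, so that every tile is home to more than $M$ vertices.
\end{lemma}

\begin{proof}
Let $\beta=1/(2000\log n)$. Among the nonempty vertex sets $W$ of the bipartite double cover of $G_0$, choose one which maximises $e(W)/|W|-\beta d_0\log|W|$. Comparison with the whole cover gives $e(W)/|W|\ge0.499d_0$. Comparison with the sets $W-v$ shows that all degrees in $W$ are at least $e(W)/|W|$. If $U\subseteq W$ and $|U|\le|W|/2$, then comparison with $U$ and $W\setminus U$ shows that at least $\beta d_0|U|\log2$ edges join them. So $W$ is a tile with the required degrees and expansion.

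A random walk in the cover, started at a uniformly random vertex of $W$, leaves $W$ within two steps with probability at most $0.004$. So at least $0.96|W|$ vertices of $W$ are good. Select each left translate of $W$ independently with probability $10\log n/|W|$. With probability $1-o(1)$, every vertex is good in some selected side and lies in at most $\mu$ of them. Choose the homes uniformly at random among the sides in which the vertex is good. Wvhp each tile is then home to at least $d/(8\mu)$ vertices.
\end{proof}

Fix these tiles. Each lies within one coset. We now decide roughly where the routers of different tiles will be joined. A \emph{request} is a signed arc $\pm(x,y)$ of $G_0$. Its \emph{random translate} is the arc $(t'tx,t'ty)$ if the sign is positive, and $(ty,tx)$ if it is negative, where $t,t'\in S_0$ are independent and uniform.

\begin{lemma}\label{requests}
There are lists $\varphi_1,\dots,\varphi_k$ of requests with $\partial\varphi_i=-\partial C_i$ such that the following hold.
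\begin{itemize}
\item[\rm(i)] If every vertex is replaced by its home tile, then the positive requests in $\varphi_i$ connect the tiles of each coset.
\item[\rm(ii)] For each $i$, the expected number of translates of requests in $\varphi_i$ which contain a given vertex is at most $T/M$. The expected number of translates of all requests which lie on a given edge is also at most $T/M$.
\end{itemize}
\end{lemma}

\begin{proof}
Start with $\varphi_i=-\psi_i$. Independently for each colour $i$ and each edge $xy$ of $G_0$, with probability $p=\log^2n/(Md)$ add both requests $+(x,y)$ and $-(x,y)$ to $\varphi_i$. By Lemmas~\ref{bigcuts} and~\ref{tiles}, identifying vertices with the same home tile turns each coset into an $Md/10$-edge-connected multigraph. So (i) holds wvhp by (F2) and a union bound.

A given translate contains a given vertex, or lies on a given edge, with probability at most $2/d_0$. The added requests contribute on average $2pd_0$ and $2pk$ to the two quantities in (ii), so wvhp they contribute $O(\log^2n/M)$. Left translation preserves directions. So by Lemma~\ref{cross}(iii), the lists $\psi_i$ contribute $O(M^4/d)$ and $O(d^{-0.1})$.
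\end{proof}

\section{Planting the routers}\label{planting}

Give each edge of $G_0$ an independent uniform \emph{label} in $\{0,1,2\}$, and \emph{flag} it independently with probability $1/2$. The batches $r\le q/2$ form the \emph{first half}. For them, $1$ is the \emph{own} label and $2$ is the \emph{foreign} label. For the \emph{second half} it is the other way round.

In each batch, each vertex $v$ receives a random \emph{type}. For every side $Z\ni v$, it becomes a \emph{pool vertex} of $Z$ with probability $zd_Z(v)$. It becomes a \emph{start}, an \emph{end} or a \emph{port} of $Z$ with probability $\omega d_Z(v)$ each. These outcomes are mutually exclusive. If none occurs, then $v$ is \emph{ordinary} and receives a uniformly random \emph{layer} in $\{1,\dots,L-1\}$. In addition, $v$ is declared \emph{spare} in this batch with probability $\sigma$.

All these choices are independent, with one exception. We couple the types of $v$ in batches $1,\dots,4$ so that they are pairwise independent and at most two of them are non-ordinary. (Let $\nu\le2z\mu$ be the probability of being non-ordinary. Let the set of non-ordinary batches be any given pair with probability $\nu^2$, any given singleton with probability $\nu-3\nu^2$, and empty otherwise.)

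We make two kinds of \emph{changes} in batch $r$. First, every endpoint $v$ of a cross edge whose colour is in batch $r$ becomes a port of $Z(v)$. Now write $Z_r$ for the set of vertices whose type belongs to the side $Z$, and write $A_r$ and $B_r$ for the sets of ends and starts. Second, we turn some spare starts and ends into ports of the same side, so that
\begin{equation}\label{balance2}
|Z_r\setminus A_r|=|\overline Z_r\setminus B_r|\quad\text{for every side }Z.
\end{equation}
This is possible wvhp. Indeed, before any changes the two quantities in (\ref{balance2}) have equal expectations, and the first changes affect at most $5M^2k_r$ vertices per coset. So wvhp the quantities differ by $O(M^2d/q+\sqrt{|Z|}\log n)$. This is much less than the number of spare ends of $Z$, or of spare starts of $\overline Z$, which is wvhp $\Omega(\sigma\omega|Z|)$. Converting these vertices does not affect the other equations.

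From now on, types refer to the situation after the changes. Wvhp the following holds, where the last statement uses Lemma~\ref{cross}(ii).
\begin{itemize}
\item[(P1)] Each vertex has at most $2\sigma d$ changed neighbours in each batch, and is itself changed in at most $2\sigma q$ batches. It is ordinary in at least one of the batches $1,\dots,4$.
\end{itemize}

The slot $v^+$ is \emph{free} in batch $r$ if $v$ is ordinary or an end. The slot $v^-$ is free if $v$ is ordinary or a start. Let $o_r$ be the indicator function of the slots which are not free. Before the changes its expectation is the function $\alpha$ given by $\alpha(v^\pm)=(z+2\omega)\sum_{Z\ni v}d_Z(v)$.

Divide each batch into \emph{teams} of two or three colours.

\begin{lemma}\label{plant}
Wvhp there are edge-disjoint graphs $\Pi_1,\dots,\Pi_k\subseteq G$ with the following properties, where $r$ denotes the batch of $i$.
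\begin{itemize}
\item[\rm(i)] $\Pi_i$ consists of $C_i$ and edges of foreign label. Each vertex $v$ has degree $o_r(v^+)+o_r(v^-)$ in $\Pi_i$.
\item[\rm(ii)] For each tile with sides $Z,\overline Z$ and each team of batch $r$, the graphs $\Pi_i$ of the team contain a router on $Z_r\cup\overline Z_r$.
\item[\rm(iii)] The edges of $\Pi_i$ outside these routers connect the sets $Z_r\cup\overline Z_r$ of all the tiles.
\item[\rm(iv)] The graphs $\Pi_i$ of one half are chosen independently of the types in the other half.
\end{itemize}
\end{lemma}

\begin{proof}
We treat each half separately, without looking at the types in the other half. This ensures (iv). The two halves use different labels, so they do not compete for edges.

\medskip\noindent\textbf{Links.} Consider a request $\pm(x,y)$ in $\varphi_i$. Call a translate \emph{suitable} if its edge is flagged and has foreign label, and its tail and head are unchanged ports in batch $r$ of the following sides: $Z(x)$ and $Z(y)$ for a positive request, and $\overline{Z(y)}$ and $\overline{Z(x)}$ for a negative one. Since $x$ and $y$ are good in their homes, the random translate has its endpoints in these sides with probability at least $0.8$. So wvhp the labels, flags and types are such that every random translate is suitable with probability at least $\omega^3$.

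Condition each translate on being suitable. Say that two translates conflict if they share an edge, or have the same colour and share a vertex. By Lemma~\ref{requests}(ii), each translate has at most $3\omega^{-3}T/M<1/8$ conflicts in expectation. So by (F1) we can avoid all conflicts. Call the resulting arcs \emph{links}, and let $E_i$ consist of $C_i$ and the links of colour $i$. Then $E_i$ is a matching on the ports. By Lemmas~\ref{cross}(i) and~\ref{requests}(i), it connects the tiles as required in (iii).

Let the \emph{charge} of an arc whose tail is a port of $Z$ and whose head is a port of $Z'$ be the formal difference $[Z]-[\overline{Z'}]$. The link chosen for $\pm(x,y)$ has charge $\pm([Z(x)]-[\overline{Z(y)}])$, and a cross arc $(x,y)$ has charge $[Z(x)]-[\overline{Z(y)}]$. Since $\partial\varphi_i+\partial C_i=0$, the total charge of $E_i$ is zero. In other words, $E_i$ has as many tails in $Z_r$ as heads in $\overline Z_r$, for every side $Z$.

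\medskip\noindent\textbf{Routers.} Let $p=1/(25z^2\mu^2d)$. Suppose that $xy$ is an unflagged edge of foreign label, with $x\in Z_r$ and $y\in\overline Z_r$. Give it to each team of batch $r$ with probability $p/(d_Z(x)d_{\overline Z}(y))\le5p$. Wvhp no edge has two non-ordinary endpoints in more than $5z^2\mu^2q$ batches, and each batch has at most $d/q$ teams. So we can make these events disjoint for each edge, and independent for different edges.

Fix a team and a tile. Let $F$ be the graph between $Z_r$ and $\overline Z_r$ given to this team, and let $W$ be the set of its starts, ends and ports. Let $D=pzd_0/6\ge T^{100}$. Wvhp every vertex of $F$ has $(1\pm1/T)D$ neighbours in $F-W$, and $O(\omega D/z)\le D/T^{10}$ neighbours in $W$. Wvhp $F$ has at least $|F|/T^{20}$ starts.

Moreover, wvhp $F-W$ is an $\Omega(1/\log n)$-expander, by Lemma~\ref{exp}. Indeed, first expose the pool of $Z$ and apply (iii). Delete its vertices from $\overline Z$ using (i), and expose the pool of $\overline Z$ using (iii). Delete the changed vertices using (i). Finally expose the labels, flags and teams using (iv).

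Apply Lemma~\ref{router}, where $A_i$ consists of the ends of $F$ and the tails of $E_i$ in $F$, and $B_i$ consists of the starts of $F$ and the heads of $E_i$ in $F$. Then (\ref{balance}) follows from (\ref{balance2}) and the previous paragraph on charges. Let $\Pi_i$ consist of $E_i$ and the graphs $R_i$ for all tiles. In $\Pi_i$, starts and ends have degree $1$, while pool vertices and ports have degree $2$. This proves (i) and (ii).
\end{proof}

Call the edges of $\bigcup\Pi_i$ \emph{planted}. Note that all cross edges are planted, and no edge of label $0$ is.

\section{Splitting into 2-factors}\label{splitting}

An arc $(x,y)$ of $G_0$ is a \emph{hub arc} for batch $r$ if $x$ is an end and $y^-$ is free, or if $x^+$ is free and $y$ is a start. It is \emph{allowed} for batch $r$ if it is a hub arc, or if $x,y$ are ordinary and lie in layers $j,j+1$ for some $j$. The aim of this section is to prove the following.

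\begin{lemma}\label{split}
Wvhp the unplanted edges can be oriented and partitioned into sets $D_1,\dots,D_q$, such that $D_r$ consists of allowed arcs for batch $r$ and $\partial D_r=k_r(1-o_r)$.
\end{lemma}

\subsection{Averaging over parallel arcs}
A \emph{flow} is a real function on the arcs of $G_0$. For a flow $\xi$ and a function $m$ on slots, put
$$\|\xi\|_\parallel=\max_{(x,y)}\Big|\sum_{t\in S_0}\xi(tx,ty)\Big|,\qquad\|m\|_*=\inf\{\|\xi\|_\parallel:\partial\xi=m\}.$$
Note that $\|m^{\rev}\|_*=\|m\|_*$ and $\|1\|_*\le1$. Call $m$ \emph{$\eps$-small} if $\|m\|_\infty\le\eps d$ and $\|m\|_*\le\eps d$. The next lemma is our substitute for expansion.

\begin{lemma}\label{smooth}
If $m$ is $\eps$-small, then $m=\partial f$ for some flow $f$ with $\|f\|_\infty\le4\eps$.
\end{lemma}

\begin{proof}
Choose $\xi$ with $\partial\xi=m$ and $\|\xi\|_\parallel\le1.5\eps d$. Replace each arc $(x,y)$ by the average over $t\in S_0$ of
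\begin{equation}\label{three}
(x,tx)-(ty,tx)+(ty,y).
\end{equation}
This does not change $\partial\xi$. The resulting flow is
$$f(u,v)=\frac1{d_0}\Big(m(u^+)+m(v^-)-\sum_{t\in S_0}\xi(tv,tu)\Big).\qedhere$$
\end{proof}

We also need to move flows onto hub arcs. For a walk $b,x,y,a$ in $G_0$ with $a\ne b$, call $u\in S_0$ \emph{generic} if $\{ub,ux,uy,ua\}$ is disjoint from $\{b,x,y,a\}$. This excludes at most $16$ elements. Put
$$Q(x,y,b,a,u)=(x,b)-(ub,b)+(ub,ux)-(uy,ux)+(uy,ua)-(a,ua)+(a,y).$$
Then $\partial Q=\partial(x,y)$. We call the middle five terms \emph{inner}.

\begin{lemma}\label{reroute}
Let $f$ be a flow. For each vertex $x$ let $B(x)$ and $A(x)$ be sets of at least $\rho d$ neighbours of $x$. For each arc $(x,y)$, each $b\in B(x)$ and each $a\in A(y)$, suppose that $a\neq b$ and that we are given a set of at least $\rho d$ generic elements $u$. Replace each $(x,y)$ in $f$ by the average of $Q(x,y,b,a,u)$, taken over $u$ and then over $b$ and $a$. Then:
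\begin{itemize}
\item[\rm(i)] $\partial f$ does not change;
\item[\rm(ii)] the first terms contribute $\partial f(x^+)/|B(x)|$ in total to $(x,b)$, and the last terms contribute $\partial f(y^-)/|A(y)|$ in total to $(a,y)$;
\item[\rm(iii)] the contributions to any arc have absolute values summing to at most $7\|f\|_\infty/\rho^3$.
\end{itemize}
\end{lemma}

\begin{proof}
Parts (i) and (ii) are immediate. Each tuple $(x,y,b,a,u)$ has a coefficient of absolute value at most $\|f\|_\infty/(\rho d)^3$. A given arc occurs in a given position for at most $d^3$ tuples.
\end{proof}

The original types and the labels give the following wvhp, since by (P1) the changes are negligible. For (P3), note that in batches $1,\dots,4$ a vertex which is a start or an end in two of them is ordinary in the others.
\begin{itemize}
\item[(P2)] For each batch $r$ and each walk $b,x,y,a$ with $a\ne b$, there are at least $\omega^9d$ generic $u$ such that the inner terms have label $0$, and in both batch $r$ and batch $1$ the vertices $ub,uy$ are ends and $ux,ua$ are starts.
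\item[(P3)] For all batches $r$ and $r'\le4$, each vertex $x$ has at least $\omega^9d$ neighbours $b$ such that $xb$ has label $0$, $b$ is a start in batches $r$ and $r'$, and $b^-$ is free in batch $1$. The same holds for ends and $b^+$.
\item[(P4)] For any two disjoint sets of at most four vertices each, there are at least $\omega^9q$ batches in which the first set consists of ends and the second consists of starts.
\item[(P5)] For each arc $(x,y)$, there are at least $d/30$ elements $t$ for which (\ref{three}) consists of three distinct edges of label $0$.
\end{itemize}

\begin{lemma}\label{occupied}
Wvhp $\|o_r-\alpha\|_*\le\sigma T$ for all $r$. Also $\|\alpha\|_*\le1$.
\end{lemma}

\begin{proof}
For a side $Z$, define $m_Z$ on the slots $x^+$ $(x\in Z)$ and $y^-$ $(y\in\overline Z)$ by
$$m_Z(x^+)=\one_{Z_r\setminus A_r}(x)-(z+2\omega)d_Z(x),\qquad m_Z(y^-)=\one_{\overline Z_r\setminus B_r}(y)-(z+2\omega)d_{\overline Z}(y).$$
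Then $\sum_Zm_Z=o_r-\alpha$. By (\ref{balance2}), $m_Z$ has the same sum over both kinds of slots. On the arcs from $Z$ to $\overline Z$ define
$$\xi_Z(x,y)=\frac{m_Z(x^+)}{d_Z(x)d_0}+\frac{m_Z(y^-)}{d_{\overline Z}(y)d_0}.$$
Before the changes, the values of $m_Z$ have mean zero, and they are independent for distinct vertices. So by concentration and (P1), wvhp $\|\sum_Z\xi_Z\|_\parallel=O(\sigma\mu)$ and $\|m_Z-\partial\xi_Z\|_\infty=O(\sigma)$.

The function $m_Z-\partial\xi_Z$ also has the same sum over both kinds of slots, and the tile is an $\Omega(1/\log n)$-expander with degrees of order $d$. So by the max-flow min-cut theorem this function equals $\partial\xi_Z'$, where $\xi'_Z$ is supported on the arcs from $Z$ to $\overline Z$ and $\|\xi'_Z\|_\infty=O(\sigma\log n/d)$. Thus $\|o_r-\alpha\|_*=O(\sigma\mu\log n)$. Finally, $\alpha$ is the image under $\partial$ of the sum over $Z$ of the flows with value $(z+2\omega)/d_0$ on all arcs from $Z$ to $\overline Z$.
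\end{proof}

\subsection{A fractional solution}
A \emph{plan} is a family of nonnegative flows $w_1,\dots,w_q$, with $w_r$ supported on the unplanted allowed arcs for batch $r$, such that $\sum_r(w_r(x,y)+w_r(y,x))=1$ for every unplanted edge $xy$. Its \emph{errors} are the functions $m_r=\partial w_r-k_r(1-o_r)$. Note that $m_r$ vanishes on slots which are not free in batch $r$. Since $G$ is $2k$-regular, Lemma~\ref{plant}(i) implies that
\begin{equation}\label{sumzero}
\sum_r(m_r+m_r^{\rev})=0.
\end{equation}

\begin{lemma}\label{fractional}
Wvhp there is a plan whose errors are all zero, and in which $w_r\ge1/(8q)$ on all hub arcs for batch $r$ of label $0$.
\end{lemma}

\begin{proof}
\textbf{An approximate plan.} Let $\omega_v$ be the probability that $v$ was originally made a start, which is also that for an end. Let $p_v$ be the probability of any given layer, and let $\pi_v=1-\alpha(v^+)$. Then $p_v\le\omega_v/2$ and $(L-1)p_v+\omega_v=\pi_v$.

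Fix a batch $r$, and define $\tau_v,\chi_v\in\mathbb R^L$ as follows. If $v$ is ordinary in layer $j$, let $\tau_v=e_{j+1}$ and $\chi_v=e_j$. Otherwise, with $\theta=p_v/\omega_v$, let
$$\tau_v=\theta e_1+(1-\theta)\one/L\ \text{ if $v$ is an end},\qquad\chi_v=\theta e_L+(1-\theta)\one/L\ \text{ if $v$ is a start}.$$
In all other cases the vector is zero. Put $\kappa_r(x,y)=L\langle\tau_x,\chi_y\rangle/(\pi_x\pi_y)$. Then $0\le\kappa_r\le2L$, the function $\kappa_r$ is supported on allowed arcs, and it is at least $1/2$ on hub arcs. For the original types, $\mathbb E\tau_v=\mathbb E\chi_v=\pi_v\one/L$. So for these types $\mathbb E\kappa_r(x,y)=1$, and the expectation is $1/\pi_x$ given any type of $x$ with $x^+$ free. The same holds for $y^-$. The changes merely set $\kappa_r$ to zero on arcs at changed vertices.

Let $\beta$ be the flow which is $1$ on arcs of label $0$, is $2$ on unplanted arcs of own label, and is zero otherwise. Put $w'_r=\beta\kappa_r/(2q)$. The planted edges of own label are those planted in $G_0$ by the other half. So by Lemma~\ref{plant}(iv), $\beta$ is independent of the types in batch $r$. By Lemma~\ref{plant}(i),
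$$\partial\beta=d_0+\partial(\one_{\rm own}-\one_{\rm foreign})-2\sum_{r'}k_{r'}(o_{r'}+o_{r'}^{\rev})+2\sum_i\big(\partial C_i+(\partial C_i)^{\rev}\big),$$
where the sums run over the batches and colours of the other half. We claim that wvhp $\partial\beta-d(1-\alpha)$ is $2\sigma T$-small. Wvhp the second term is $d^{-0.4}$-small. The last term is $4d^{-0.1}$-small by Lemma~\ref{cross}(iii). The third term differs from $-d\alpha$ by a $1.5\sigma T$-small function: use Lemma~\ref{occupied} for $\|\cdot\|_*$, and concentration over the batches together with (P1) for $\|\cdot\|_\infty$. This proves the claim.

Now expose the types in batch $r$. By concentration and (P1), wvhp $\|\beta(\kappa_r-1)\|_\parallel=O(\sigma Ld)$, and at every free slot $v^\pm$,
$$\partial w'_r(v^\pm)=\frac{\partial\beta(v^\pm)}{2q\pi_v}+O(\sigma Ld/q)=k_r+O(\sigma Ld/q).$$
Moreover,
$$\partial w'_r-k_r(1-o_r)=\frac{\partial(\beta(\kappa_r-1))}{2q}+\frac{\partial\beta-d(1-\alpha)}{2q}+\Big(\frac kq-k_r\Big)(1-\alpha)+k_r(o_r-\alpha).$$
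So this function is $O(\sigma L/q)$-small. By concentration over the batches and (P1), wvhp every unplanted edge $xy$ has total weight $\sum_r(w'_r(x,y)+w'_r(y,x))=1+O(\sigma L\log n)$. Dividing by these totals alters each weight by $O(\sigma L^2\log n/q)$. So we obtain a plan $(w_r)$ whose errors $m_r$ are $q^{-4/3}$-small, and in which hub arcs of label $0$ have weight at least $1/(5q)$.

\medskip\noindent\textbf{Removing the errors.} By Lemma~\ref{smooth}, $m_r=\partial f_r$ with $\|f_r\|_\infty\le4q^{-4/3}$. Replace each arc in $f_r$ by the average of (\ref{three}) over the elements $t$ given by (P5). Now $f_r$ is supported on label $0$, and its bound has grown by a factor of at most $90$. By (\ref{sumzero}), the flow $f(x,y)=\sum_r(f_r(x,y)+f_r(y,x))$ satisfies $\partial f=0$. So after subtracting $f/(2q)$ from every $f_r$ we still have $\partial f_r=m_r$, and also
\begin{equation}\label{cancel}
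\sum_r(f_r(x,y)+f_r(y,x))=0\ \text{ for all edges }xy,\qquad\|f_r\|_\infty=O(q^{-4/3}).
\end{equation}

Apply Lemma~\ref{reroute} to $f_r$ with $\rho=\omega^9$. Let $B(x)$ and $A(x)$ be the starts and ends of batch $r$ joined to $x$ by edges of label $0$, and take the elements $u$ from (P2). The new flow is supported on hub arcs of label $0$ for batch $r$. For the inner terms this is clear. For the other terms it follows from Lemma~\ref{reroute}(ii), as $m_r$ vanishes on slots which are not free. Subtract the new flow from $w_r$. This makes all errors zero, but disturbs the edge totals.

To repair these, consider each term $\lambda Q(x,y,b,a,u)$ which was subtracted. The flow $Q(x,y,b,a,u)-(x,y)$ lies in the kernel of $\partial$. It is supported on arcs of label $0$ from $\{x,a,ub,uy\}$ to the disjoint set $\{y,b,ux,ua\}$. By (P4), all of these are hub arcs for at least $\rho q$ batches. Share $\lambda(Q(x,y,b,a,u)-(x,y))$ equally among these batches, and add it to their weights.

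The errors remain zero. By (\ref{cancel}), every edge has its original total weight again. By Lemma~\ref{reroute}(iii), each weight has changed by $O(q^{-4/3}\rho^{-4})=o(1/q)$, and only hub arcs of label $0$ are affected.
\end{proof}

\subsection{Handing on the errors}

\begin{proof}[Proof of Lemma~\ref{split}]
Take the plan from Lemma~\ref{fractional}. An \emph{option} for an edge is a batch together with an orientation. It is a \emph{hub option} if it gives a hub arc. Each unplanted edge independently picks its \emph{first option} with the probabilities given by the plan. This yields an integral plan, whose errors we again denote by $m_r$. Wvhp they are $d^{-0.4}$-small.

Each edge of label $0$ also picks a uniformly random \emph{second option}. Independently, it joins at most one of five reservoirs, the $j$th with probability $\delta_j$ $(0\le j\le4)$. So it lies in reservoir $j$ and has two prescribed hub options with probability at least $\delta_j/(16q^2)$.

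In round $j$ we move some edges of reservoir $j$ to their second options, which will always be hub options. Wvhp reservoir $j$ contains at most $2\delta_jd$ edges at each vertex, and at most $2\delta_jd$ edges of each set $\{(tx)(ty):t\in S_0\}$. So whichever edges we move, all errors are $10\delta_j$-small after round $j$. The counts of available edges below depend only on the initial random choices, and there are polynomially many of them, so they all hold wvhp.

\medskip\noindent\textbf{Round 0.} Here we achieve $\sum_rm_r=0$. Put $e(v)=\sum_rm_r(v^+)$, so that $\sum_rm_r(v^-)=-e(v)$ by (\ref{sumzero}). It suffices to reverse a set of arcs whose outdegree minus indegree at each $v$ is $e(v)$.

By Lemma~\ref{smooth}, $\sum_rm_r=\partial f$ with $\|f\|_\infty\le4qd^{-0.4}$. Sending $\max\{0,(f(x,y)-f(y,x))/2\}$ units along each arc $(x,y)$ gives net outflow $e(v)$ at each $v$. Call an arc \emph{reversible} if it lies in reservoir $0$, its first option has this orientation, and its second option is a hub option with the opposite orientation. By (P4) and (P5), for each $(x,y)$ at least $\delta_0^4d$ of the directed paths $x,tx,ty,y$ consist of reversible arcs. Spread the amount on $(x,y)$ evenly over these paths. Then each arc carries at most $3\|f\|_\infty/\delta_0^4\le1$. By the integrality of flows, the required set of reversible arcs exists.

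\medskip\noindent\textbf{Rounds 1--4.} From now on orientations are kept, so $\sum_rm_r=0$ persists. In round $1$ we make $m_r=0$ for all $r\ge5$. In rounds $2,3,4$ we do so for $r=4,3,2$ respectively. In each case, batch $r$ exchanges edges only with its \emph{helpers}, the batches $r'<\min\{r,5\}$. So an error which has been removed never returns.

Suppose that we treat batch $r$ in round $j$. Every slot at which $m_r\ne0$ is free in batch $r$ and in some helper. For $r\ge5$ this follows from (P1). For $r\le4$ it holds because $m_1+\dots+m_r=0$.

Consider the arcs of reservoir $j$ whose two options are hub options with this orientation, one in batch $r$ and the other in a helper. Call such an arc \emph{addable} if batch $r$ is its second option, and \emph{removable} if batch $r$ is its first option. These arcs have not been touched before, and no other batch treated in this round can use them.

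By Lemma~\ref{smooth}, $-m_r=\partial f$ with $\|f\|_\infty\le40\delta_{j-1}$. We apply Lemma~\ref{reroute} with $\rho=\delta_j^6$ and the following sets.
\begin{itemize}
\item If $m_r(x^+)\ne0$, choose a helper $r'$ in which $x^+$ is free. Let $B(x)$ consist of those $b$ from (P3) for which $(x,b)$ is addable, if $m_r(x^+)<0$, or removable, if $m_r(x^+)>0$. If $m_r(x^+)=0$, take all $b$ from (P3) with $r'=1$. Define $A(y)$ symmetrically.
\item Given $x,y,b,a$, take those $u$ from (P2) for which every inner arc is addable or removable, according as its coefficient in $f(x,y)Q(x,y,b,a,u)$ is positive or negative. (If $b=y$ or $a=x$, some inner terms coincide, and we use their net coefficient.)
\end{itemize}
Here $a\ne b$, since $a$ is an end and $b$ is a start in batch $r$. All inner arcs are hub arcs for both batch $r$ and batch $1$. So each $u$ from (P2) qualifies with probability at least $(\delta_j/(16q^2))^5$, and each edge affects only boundedly many $u$. Thus wvhp all these sets have size at least $\frac12\omega^9(\delta_j/(16q^2))^5d\ge\rho d$.

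By Lemma~\ref{reroute} we obtain a flow $f'$ with $\partial f'=-m_r$ and $\|f'\|_\infty\le280\delta_{j-1}/\delta_j^{18}\le1$. It is positive only on addable arcs and negative only on removable arcs. The matrix of $\partial$ is the incidence matrix of a bipartite graph, so it is totally unimodular. Hence there is such a flow with values in $\{-1,0,1\}$. Moving the edges in its support to their second options makes $m_r=0$.

After round $4$ we have $m_r=0$ for all $r\ge2$. As $\sum_rm_r=0$, also $m_1=0$.
\end{proof}

\section{Completing the proof}\label{completing}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix an outcome for which Lemmas~\ref{plant} and~\ref{split} hold. View $D_r$ as a bipartite graph on the slots which are free in batch $r$. It is $k_r$-regular, so by K\H{o}nig's theorem it splits into $k_r$ perfect matchings. Give one of them to each colour $i$ of the batch, and let $F_i$ be its union with $\Pi_i$. By Lemma~\ref{plant}(i), $F_1,\dots,F_k$ is a decomposition of $G$ into $2$-factors.

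An ordinary vertex has one incoming and one outgoing arc in $F_i$, and the layer increases along every allowed arc between ordinary vertices. So every cycle of $F_i$ contains a non-ordinary vertex, that is, it meets one of the sets $Z_r\cup\overline Z_r$.

Now apply Definition~\ref{routerdef}(b) to all the routers from Lemma~\ref{plant}(ii), one after another. They are edge-disjoint, so each of them is intact when its turn comes, and vertex sets of cycles only ever merge. At the end, each set $Z_r\cup\overline Z_r$ lies on a single cycle of $F_i$, and every cycle of $F_i$ contains such a set. The edges outside the routers have kept their colours. So by Lemma~\ref{plant}(iii) each $F_i$ is connected, and hence is a Hamilton cycle.
\end{proof}

Finally, we give the example mentioned in the introduction, which follows the construction in~\cite{BD}. The group $A_5$ acts arc-transitively on the Petersen graph. Let $K\cong S_3$ be the stabiliser of a vertex, and let $t$ be an involution which reverses an edge at this vertex. Put $\Gamma=A_5\times\mathbb Z_m$ and $S=((K\times\mathbb Z_m)\setminus\{1\})\cup\{t\}$. Then $\Cay(\Gamma,S)$ is connected and has valency $d=6m=n/10$. It consists of ten cliques of order $d$, each left by exactly $d$ edges, and contracting them gives the Petersen graph with multiple edges. In a Hamilton decomposition, each of the $d/2$ cycles would use exactly two of the edges leaving each clique. It would therefore contract to a Hamilton cycle of the Petersen graph, which does not exist.

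\end{document}
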